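\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\s}{\mathfrak s}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\itm}[1]{\smallskip\noindent(#1)}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\fin}{\hfill$\Box$\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}

\begin{document}
\title{Associated pairs and the branching law of an arbitrary admissible restriction}
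\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Branching laws, admissible restriction, Blattner's formula, nilpotent homology}
\subjclass[2020]{Primary 22E46; Secondary 17B10}

\begin{abstract}
Let $H$ be a reductive subgroup of a real reductive group $G$, and let $V$ be a Harish-Chandra module for $G$ which is admissible for a maximal compact subgroup of $H$. We give a formula, in terms of the character of $V$, for the multiplicity in $V$ of every irreducible representation of $H$. Neither unitarity nor regularity is assumed. The coefficients of the formula are finite sums of Blattner functions. For a symmetric pair they are compact multiplicities of finitely many virtual representations attached to the associated pair.
\end{abstract}
\maketitle

\section*{Introduction}

For compact connected groups, Kostant's formula decomposes any irreducible representation under any closed connected subgroup. For noncompact reductive groups no general method is known, see \cite[\S1.4]{Ksur}. The natural class in which to look for one is that of the admissible restrictions of Kobayashi \cite{K123}, where the spectrum is discrete and the multiplicities are finite. There are criteria to recognize such restrictions \cite{Kadm}, \cite{Ki}, but their branching laws have been computed only for particular families. Discrete series are treated in \cite{GW}, \cite{DV}, \cite{Pa}, \cite{OV}, highest weight modules in \cite{Kmf}, \cite{MO}, and minimal representations of $O(p,q)$ in \cite{KO}. For Zuckerman modules, Oshima obtained the branching laws for symmetric pairs \cite{O1} and upper bounds for general pairs \cite{O2}. Januszewski \cite{Ja} showed that characters defined by nilpotent cohomology are compatible with restriction once a Weyl denominator is inverted. This determines the multiplicities under further hypotheses, which control the kernel of that localization.

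In this note we compute the branching law of every admissible restriction. We start from the idea of Vargas \cite{Va}. For a discrete series representation and a symmetric pair $(G,H)$, he observed that when the noncompact roots of $H$ are removed from the partition function, what is left is Blattner's formula for the associated group $H_0$. Thus multiplicities for $H$ are multiplicities for the maximal compact subgroup shared by $H$ and $H_0$. For a general representation this cannot be the whole answer, because a compact group does not see the continuous Langlands parameter. We show that it becomes the whole answer when it is applied once for each Cartan subgroup of $H$.

We now fix notation. $G$ is an open subgroup of the real points of a connected reductive algebraic group, and $H\subset G$ is an open subgroup of the real points of a connected reductive algebraic subgroup. Complexified Lie algebras are denoted by German letters, and real ones carry the subscript $\R$. Let $\theta$ be a Cartan involution which preserves $H$, with $\g=\fk+\p$, and put $K=G^\theta$, $L=K\cap H$. We fix a form $(\,,)$ on $\g$, invariant under $G$ and $\theta$, positive on $\p_\R$ and negative on $\fk_\R$. Let $\q$ be the orthogonal complement of $\h$. For a symmetric pair we take $\theta$ and the form compatible with the involution, so that $\h_0=\fl+\p\cap\q$ is the associated subalgebra. Harish-Chandra modules have finite length. A module for a compact group is \emph{admissible} if all its multiplicities are finite.

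\itm{0.1} Throughout, $V$ is a nonzero Harish-Chandra module for $G$ which is admissible for $L$.

\smallskip
The center of $\mathcal U(\h)$ preserves the $L$-isotypic components, so $V=\bigoplus_\chi V_\chi$ is the sum of its generalized eigenspaces. Each $V_\chi$ has finite length, since it is admissible and only finitely many irreducible modules have infinitesimal character $\chi$. Hence an irreducible $(\h,L)$-module $\sigma$ has a finite multiplicity $m^H(V,\sigma)$ as a composition factor of $V$. For unitary $V$ this is its multiplicity in the Hilbert sum decomposition.

\itm{0.2} Let $C=UA$ run over $\theta$-stable representatives of the conjugacy classes of Cartan subgroups of $H$. Here $U=C\cap L$ and $A=\exp\fa_\R$ with $\fa\subset\p$. Let $MA$ be the Langlands decomposition of the centralizer of $A$ in $H$, and put $L_M=L\cap M$. Then $U$ is a compact Cartan subgroup of $M$, and it is the product of $U^\circ$ and the center of $M$. We write its character group $\widehat U$ additively. We fix a positive system $\Psi=\Psi_c\cup\Psi_n$ for $(\m,\fu)$, split into compact and noncompact roots, with half sums $\rho=\rho_c+\rho_n$. Let $W_c$ be the Weyl group of $\Psi_c$, and put $W(H,C)=N_H(C)/C$, $W(M,U)=N_M(U)/U$.

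Let $\mu\in\widehat U$. For each positive system $\Psi'$ making $\mu+\rho$ dominant, let $\pi(\mu,\Psi')$ be the discrete series or limit of discrete series of $M$ with parameter $\mu+\rho$, chamber $\Psi'$ and central character $e^\mu$. It may be zero. Let $\Theta_\mu$ be the average over these $\Psi'$ of $(-1)^{|\Psi_n|+|\Psi\setminus\Psi'|}\pi(\mu,\Psi')$. For $\nu\in\fa^\star$ we define, by normalized induction, the virtual representation
$$X_C(\mu,\nu)=\Ind_{MAN}^H(\Theta_\mu\otimes e^\nu).$$
It does not depend on $N$, and its infinitesimal character is $(\mu+\rho,\nu)$. The multiplicities $[X_C(\mu,\nu):\sigma]$ depend on $H$ alone and are given by Kazhdan--Lusztig--Vogan theory \cite{Vo1}, \cite{Vo2}.

\itm{0.3} Let $Y$ be a virtual admissible $L_M$-module. For $\Psi_c$-dominant $\lambda\in\widehat U$, let $m(Y,\lambda)$ be the multiplicity in $Y$ of the representation of $UL_M^\circ$ with highest weight $\lambda$. We extend this function to $\widehat U$ by $m(Y,w(\lambda+\rho_c)-\rho_c)=\epsilon(w)m(Y,\lambda)$, $w\in W_c$, and we set
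$$b(Y,\mu)=\sum_{I\subset\Psi_n}(-1)^{|I|}\,m\Big(Y,\mu+\sum_{\beta\in I}\beta\Big).$$

\itm{0.4} Given $\nu\in\fa^\star$, we choose $x\in\fa_\R$ on which no nonzero weight of $\fa$ in $\g$ vanishes, and so that
$$(\re\nu,\alpha)\le0\quad\text{for each weight $\alpha$ of $\fa$ in $\h$ with }\alpha(x)>0.$$
Any generic $x$ near $-\re\nu$ will do. Let $\n_G$ be the sum of the positive eigenspaces of $\operatorname{ad}x$ in $\g$. Put $\n_H=\n_G\cap\h$, and let $\rho_\n\in\fa^\star$ be half the trace on $\n_H$. A subscript $\eta\in\fa^\star$ denotes a generalized weight space, and the weights which occur are called \emph{exponents}. We define
$$J_G(V)=\sum_j(-1)^jH_j(\n_G,V),\qquad Y_{C,\nu}=\big[J_G(V)\otimes S(\n_G/\n_H)\big]_{\nu+\rho_\n}.$$
For compact $C$ we simply have $Y_{C,0}=V$. Our first result is the branching law.

\begin{thm}
Assume (0.1). Then $Y_{C,\nu}$ is a virtual admissible $L_M$-module. The integers $n_C(\mu,\nu):=b(Y_{C,\nu},\mu)$ do not depend on $x$, and they vanish for $\nu$ outside a finite set. For every irreducible $(\h,L)$-module $\sigma$,
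$$m^H(V,\sigma)=\sum_C\frac1{|W(H,C)|}\sum_{\mu\in\widehat U,\ \nu\in\fa^\star}n_C(\mu,\nu)\,[X_C(\mu,\nu):\sigma].$$
\end{thm}

The sum is finite, since $(\mu+\rho,\nu)$ must represent the infinitesimal character of $\sigma$. No homology group has to be computed: we explain in (3.1) how $n_C(\mu,\nu)$ is obtained from the character of $V$, Blattner's formula and branching for compact groups.

\itm{0.5} Let $\s$ be the centralizer of $\fa$ in $\p\cap\q$. Let $\gamma\in i\fu_\R$ be positive on $\Psi_c$ and nonzero on each nonzero weight of $\fu$ in $\s$. Let $\Phi_\gamma$ be the multiset of weights of $U$ in $\s$ which are positive on $\gamma$, and let $Q_\gamma$ be its partition function. For $\lambda,\mu\in\widehat U$ we define the Blattner function
$$B(\gamma,\lambda;\mu)=\sum_{w\in W_c}\epsilon(w)\,Q_\gamma\big(w(\mu+\rho)-\rho-\lambda\big).$$
Let $\widetilde L$ be the two-fold cover of $UL_M^\circ$ defined by the spin group of $\m\cap\p$. For a symmetric pair, $\m_0:=\fl_M+\s$ is the centralizer of $\fa$ in $\h_0$.

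\begin{thm}
Assume (0.1). For each $C$ and $\nu$ there are finitely many triples $(a_j,\gamma_j,\lambda_j)$, with $a_j\in\mathbb Z$, such that
$$n_C(\mu,\nu)=\sum_ja_j\,B(\gamma_j,\lambda_j;\mu)\qquad\text{for all }\mu\in\widehat U.$$
For a symmetric pair there is a virtual Harish-Chandra module $\pi_0=\pi_0(C,\nu)$ for $(\m_0,\widetilde L)$ such that, whenever $\mu+\rho_n$ is $\Psi_c$-dominant, $n_C(\mu,\nu)$ is the multiplicity in $\pi_0$ of the $\widetilde L$-type of highest weight $\mu+\rho_n$.
\end{thm}

This $\widetilde L$-type has Harish-Chandra parameter $\mu+\rho$, the same as $\Theta_\mu$. For discrete series only the compact Cartan subgroup contributes, and \cite[Theorem 1]{Va} gives $\pi_0$ explicitly. In general we prove the existence of the triples in Theorem 2, and the explicit formula is that of Theorem 1.

Let $\sigma$ have infinitesimal character $\lambda$. Let $\xi$ run over the algebraic characters of a maximal torus for which $\lambda+\xi$ and $\lambda$ have the same sign ($+$, $0$ or $-$) on each coroot integral for $\lambda$. Translation from $\lambda$ to $\lambda+\xi$ is an equivalence of categories \cite[Ch.~7]{Vo1}. We call the images $\sigma_\xi$ of $\sigma$ a \emph{translation family}.

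\begin{cor}
The composition factors of $V$ lie in finitely many translation families, and on each family $m^H(V,\sigma_\xi)$ is a piecewise quasi-polynomial function of $\xi$. If $V$ has real infinitesimal character, then so does each of these factors.
\end{cor}

The pieces here are finitely many rational polyhedra, of any dimension. These results apply to Zuckerman modules for nonsymmetric pairs, to unipotent representations and to nonunitary modules, whenever (0.1) holds. Like the formulae of Kostant and Blattner, ours involves cancellation.

In section 1 we expand a character of $H$ in terms of the $X_C(\mu,\nu)$. In section 2 we compare the homology of $\n_H$ with that of $\n_G$. Sections 3 and 4 contain the proofs of the theorems and of the corollary. Section 5 gives a formula without signs for unitary $V$, and section 6 has two examples.

\section{Description of the characters $X_C(\mu,\nu)$}

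We write $\Theta_E$ for the character of $E$, and $D_H$, $D_M$ for the absolute values of the Weyl discriminants. Let $U'$ be the set of elements of $U$ which are regular in $M$, and put $\Delta=\prod_{\alpha\in\Psi}(1-e^{-\alpha})$. We recall five known facts.

\itm{1.1} (Hecht--Schmid \cite[Proposition 2.24, Theorem 3.6]{HS2}.) Let $MAN$ be a parabolic subgroup of a group in Harish-Chandra's class, and let $E$ be a Harish-Chandra module. Then each $H_j(\n,E)$ is a Harish-Chandra module for $MA$. If $g\in MA$ is regular and its eigenvalues on $\n$ have modulus less than one, then
$$\det(1-\Ad g\,|_\n)\,\Theta_E(g)=\sum_j(-1)^j\Theta_{H_j(\n,E)}(g).$$

\itm{1.2} For a Harish-Chandra module $Y$ for $M$, only finitely many $b(Y,\mu)$ are nonzero, and $\Delta\,\Theta_Y=\sum_\mu b(Y,\mu)e^\mu$ on $U'$. See \cite[\S4]{AS}. The connected case suffices, because $UM^\circ$ is generated by $M^\circ$ and the center of $M$.

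\itm{1.3} (Harish-Chandra \cite{HC}.) A virtual character $\Theta$ of $M$ is \emph{supertempered} if $D_M^{1/2}\Theta$ is rapidly decreasing on each Cartan subgroup. Such a character is determined by its values on $U'$. Each $\Theta_\mu$ is supertempered, and it equals $\sum_{w\in W(M,U)}w(e^\mu/\Delta)$ on $U'$.

\itm{1.4} The $X_C(\mu,\nu)$ span the virtual characters of $H$ over $\mathbb Q$. Indeed, by the Langlands classification, the characters induced from the $\pi(\mu,\Psi')\otimes e^\nu$ do so. Let $\alpha$ be simple for $\Psi'$ and orthogonal to $\mu+\rho$. The Hecht--Schmid identities say that $\pi(\mu,\Psi')=0$ if $\alpha$ is compact, and that $\pi(\mu,\Psi')+\pi(\mu,s_\alpha\Psi')$ is properly induced otherwise \cite{SV}, \cite[Ch.~8]{Vo1}. Thus $\pi(\mu,\Psi')=\pm\Theta_\mu$ modulo properly induced characters, and induction on $\dim H$ gives the claim.

\itm{1.5} Let $E$ be parabolically induced from a module $E_1$ for a Levi subgroup $H_1$. For regular $c\in C$,
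$$(D_H^{1/2}\Theta_E)(c)=\sum_g(D_{H_1}^{1/2}\Theta_{E_1})(gcg^{-1}),$$
where $g$ runs over the cosets $H_1g$ with $gCg^{-1}\subset H_1$. See \cite[\S5]{HS2}. The representatives can be taken in $L$.

\smallskip
For a Harish-Chandra module $E$ for $H$, and $\n_H$ attached to $\nu$ as in (0.4), we put
$$J_H(E)=\sum_j(-1)^jH_j(\n_H,E),\qquad n_C(E;\mu,\nu)=b\big(J_H(E)_{\nu+\rho_\n},\mu\big).$$
Expansions of the following kind go back to \cite{HC} and \cite{Ar}. We need the coefficients, so we give a proof.

\begin{pro}
The numbers $n_C(E;\mu,\nu)$ do not depend on the choice of $\n_H$, and
$$\Theta_E=\sum_C\frac1{|W(H,C)|}\sum_{\mu,\nu}n_C(E;\mu,\nu)\,X_C(\mu,\nu).$$
\end{pro}

\pf Fix $C$, $\nu$ and $\n_H$. Let $A^-$ be the set of elements of $A$ which contract $\n_H$, and let $f_\eta$ be the character of $J_H(E)_{\eta+\rho_\n}$ on $U'$. By (1.1),
$$(D_H^{1/2}\Theta_E)(ua)=D_M(u)^{1/2}\sum_\eta f_\eta(u)\,a^\eta,\qquad u\in U',\ a\in A^-.$$
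By (1.2), the $n_C(E;\mu,\nu)$ are the Fourier coefficients of $\Delta f_\nu$. In particular they are linear in $\Theta_E$. By (1.4) we may assume $\Theta_E=X_{C_1}(\mu_1,\nu_1)$. We compute $f_\nu$ by means of (1.5).

Consider one term of that sum. After conjugation by $g$, it comes from a Levi subgroup $M_2A_2\supset MA$ and a supertempered character $\Theta_2$ of $M_2$. Write $\fa=\fa'\oplus\fa_2$ with $\fa'=\fa\cap\m_2$. The term is $(D_{M_2}^{1/2}\Theta_2)(ua')$ times a character of $A_2$. By (1.1) for $M_2$, it is a finite sum of exponentials in $a'$ on the chamber which contracts $\n_H\cap\m_2$.

Suppose $\fa'\ne0$, and let $z\in\fa'_\R$ be a generic point of that chamber. By (1.3) the term tends to zero along $a'=\exp tz$ as $t\to+\infty$. So each of its exponents $\eta$ has $\re\eta(z)<0$. On the other hand, $z$ and the restriction of $\re\nu$ to $\fa'$ are both antidominant for $\n_H\cap\m_2$, and $M_2$ has compact center. Hence $\re\nu(z)\ge0$, and this term does not contribute to $f_\nu$.

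Terms with $\fa'=0$ occur only when $C_1=C$, and they are indexed by $W_A=N_H(A)/MA$. Therefore $f_\nu=0$ if $C_1\ne C$. If $C_1=C$, then $f_\nu$ is the restriction to $U'$ of
$$\Theta^\nu:=\sum_{w\in W_A,\ w\nu_1=\nu}w\Theta_{\mu_1}.$$
This does not depend on $\n_H$. Since $f_\nu$ is invariant under $W(M,U)$, (1.3) gives
$$\frac1{|W(M,U)|}\sum_\mu n_C(E;\mu,\nu)\,\Theta_\mu=\Theta^\nu.$$
The compact Cartan subgroups of $M$ are conjugate, so $|W(H,C)|=|W(M,U)|\,|W_A|$. The right hand side of the proposition is thus the average over $w\in W_A$ of $\Ind(w\Theta_{\mu_1}\otimes e^{w\nu_1})$. Each of these equals $X_C(\mu_1,\nu_1)$. \fin

\section{More on the nilpotent homology for $(G,H)$}

In this section $MAN$ is any parabolic subgroup of $H$ with $\theta$-stable Levi factor. We take a generic $x\in\fa_\R$ which is positive on $\n$, and define $\n_G$ and $\n_H=\n$ as in (0.4). By (1.1), $\fa$ acts locally finitely on $H_j(\n_H,V)=\bigoplus_\chi H_j(\n_H,V_\chi)$. There may be infinitely many exponents.

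\itm{2.1} Let a compact Lie group act orthogonally on $\mathfrak v_\R$. The \emph{null cone} is the zero set in $\mathfrak v\simeq\mathfrak v^\star$ of the invariant polynomials without constant term. A finitely generated equivariant $S(\mathfrak v)$-module supported in the null cone is admissible, because its isotypic components are finitely generated over the invariants. For graded modules the converse holds, since an invariant of positive degree is nilpotent on each finite dimensional isotypic component.

\begin{lem}
Each $H_j(\n_G,V)$ is admissible for $L_M$.
\end{lem}

\pf Choose a $K$-stable good filtration of $V$. By (2.1), the support $\mathcal V\subset\p$ of $\operatorname{gr}V$ lies in the null cone of $L$. The complex $\Lambda\n_G\otimes V$ inherits a filtration which is exhaustive and bounded below. The graded complex is the Koszul complex of $\operatorname{gr}V$ for the projection of $\n_G$ to $\p$. This projection is the orthogonal complement of the centralizer $\p^\fa$. So the Koszul homology is a finitely generated $S(\p^\fa)$-module supported in $\mathcal V\cap\p^\fa$, and its $L_M$-multiplicities bound those of $H_j(\n_G,V)$. It remains to show that $\mathcal V\cap\p^\fa$ lies in the null cone of $L_M$.

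If not, it contains a vector $\xi\ne0$ of minimal length in its $L_{M,\CC}$-orbit. Then $[\xi,\bar\xi]$ is orthogonal to $\fl_M$. Now $[\xi,\bar\xi]$ lies in $\fk$ and commutes with $\fa$. The same holds for its orthogonal projection to $\h$, which therefore lies in $\fl_M$ and so vanishes. Hence $[\xi,\bar\xi]$ is orthogonal to $\fl$. By the theorem of Kempf and Ness \cite{KN}, $\xi$ has minimal length in its $L_\CC$-orbit. Thus $\xi$ is not in the null cone of $L$, a contradiction. \fin

\begin{lem}
There is a constant $R$ such that $\re\eta(z)\ge-R|z|$ for every exponent $\eta$ of $H_\ast(\n_H,V)$ and every $z\in\fa_\R$ in the closed dominant chamber.
\end{lem}

\pf Realize $V$ in a Hilbert space representation $\pi$ of $G$ \cite[\S4.2]{Wa}. There is $R$ with $\|\pi(\exp z)\|=O(e^{R|z|})$ on $\p_\R$. The vectors of $V$ are analytic, so the closure of $V_\chi$ is $H$-invariant. By admissibility its space of $L$-finite vectors is $V_\chi$. Hence the matrix coefficients of all the $V_\chi$ obey this bound, with the same $R$.

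Suppose first that $MAN$ is minimal. The minimal exponents of $H_0(\n_H,V_\chi)$, for the order defined by the positive roots, are the leading exponents of the matrix coefficients of $V_\chi$ on the negative chamber \cite{CM}, \cite[\S6]{HS2}. Evaluating these coefficients on $\exp(-tz)$, we obtain the inequality for the minimal exponents and generic dominant $z$, and then for all dominant $z$ by continuity. Every exponent of $H_j(\n_H,V_\chi)$ is a minimal exponent of $H_0(\n_H,V_\chi)$ plus a sum of positive roots \cite[Proposition 2.32]{HS2}. This settles the minimal case.

In general, let $\n_0\supset\n_H$ belong to a minimal parabolic subgroup contained in $MAN$. Let $j$ be the least degree with $H_j(\n_H,V_\chi)_\eta\ne0$. By Casselman's subrepresentation theorem, $H_0(\n_0\cap\m,H_j(\n_H,V_\chi)_\eta)\ne0$. By the choice of $j$, this term survives in the Hochschild--Serre spectral sequence. So $\eta$ is the restriction to $\fa$ of an exponent of $H_j(\n_0,V_\chi)$, and the minimal case applies. \fin

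Let $d$ be the least value of $\re\eta(x)$ on the finitely many exponents of $H_\ast(\n_G,V)$. Let $c>0$ be the least eigenvalue of $\operatorname{ad}x$ on $\n_G$, with $c=1$ if $\n_G=0$. We put $\fe=\n_G/\n_H$. The identity (2.2) below is of the kind used in \cite{Ja}. Lemma 2 is what allows us to solve it for $J_H(V)$.

\begin{pro}
Each $H_j(\n_H,V)_\eta$ is admissible for $L_M$, and it vanishes if $\re\eta(x)<d$. As virtual $L_M$-modules,
$$J_H(V)_\eta:=\sum_j(-1)^jH_j(\n_H,V)_\eta=\big[J_G(V)\otimes S(\fe)\big]_\eta.$$
\end{pro}

\pf Filter $\Lambda\n_G\otimes V$ by the number $p$ of exterior factors not in $\n_H$. The $p$-th quotient is the standard complex of $\n_H$ with coefficients in $\Lambda^p\fe\otimes V$, shifted by $p$. Filter $\Lambda^p\fe$ further by the eigenvalues of $x$, so that $\n_H$ acts trivially on the quotients. We obtain a finite filtration, stable under $\fa$ and $L_M$, whose first term is $\Lambda\n_H\otimes V$. The homology of the other quotients is made of the spaces
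$$H_j(\n_H,V)\otimes(\Lambda^p\fe)_\beta,\qquad p\ge1,\quad\beta(x)\ge c.$$
All terms of the resulting long exact sequences are locally $\fa$-finite, so we may pass to weight spaces. It follows that the kernel of
$$H_j(\n_H,V)_\eta\longrightarrow H_j(\n_G,V)_\eta$$
has a finite filtration by subquotients of the spaces $H_i(\n_H,V)_{\eta-\beta}\otimes(\Lambda^p\fe)_\beta$ with $\beta(x)\ge c$.

We prove the first two assertions for $\re\eta(x)<-R|x|+kc$, by induction on $k$. For $k=0$ the spaces vanish by Lemma 2. In the inductive step the kernel is admissible by the inductive hypothesis, and the target is admissible by Lemma 1. If $\re\eta(x)<d$, both are zero.

We can now take Euler characteristics, one weight and one $L_M$-type at a time:
$$J_G(V)=J_H(V)\otimes\sum_p(-1)^p\Lambda^p\fe.\eqno(2.2)$$
On both sides $\re\eta(x)$ is bounded below. Hence, when we multiply by $S(\fe)$, only finitely many terms contribute to each weight. Since $S(\fe)\otimes\sum_p(-1)^p\Lambda^p\fe=1$, the formula follows. \fin

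\section{Proof of Theorem 1}

The virtual module $Y_{C,\nu}$ is a finite sum of terms $\pm H_j(\n_G,V)_\eta\otimes S(\fe)_\beta$, and each $S(\fe)_\beta$ is finite dimensional. So $Y_{C,\nu}$ is admissible by Lemma 1. Proposition 2 gives
$$Y_{C,\nu}=\sum_\chi J_H(V_\chi)_{\nu+\rho_\n},$$
and shows that each $L_M$-type occurs in only finitely many terms on the right. The number $b(\,\cdot\,,\mu)$ involves finitely many $L_M$-types. Therefore
$$n_C(\mu,\nu)=\sum_\chi n_C(V_\chi;\mu,\nu),$$
a finite sum. By Proposition 1 it does not depend on $x$.

Next we apply Proposition 1 to each $V_\chi$, take the multiplicity of $\sigma$, and add over $\chi$. Only finitely many $(C,\mu,\nu)$ have $[X_C(\mu,\nu):\sigma]\ne0$, so the sums can be interchanged. This yields the formula of the theorem.

Finally, suppose $Y_{C,\nu}\ne0$. By Proposition 2, $\nu+\rho_\n$ is an exponent of $H_\ast(\n_H,V)$. By (0.4) the vector $z=-\re\nu$ is dominant, so Lemma 2 gives $|\re\nu|\le R+|\rho_\n|$. Also $\nu+\rho_\n=\eta+\beta$, where $\eta$ is one of the finitely many exponents of $H_\ast(\n_G,V)$ and $\beta$ is a sum of weights of $\fe$. Since $\beta(x)$ is bounded, there are finitely many such $\beta$. There are also finitely many possible $\n_G$. Thus $\nu$ lies in a finite set. \fin

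\itm{3.1} We explain how the character of $V$ gives the coefficients. Let $G_A$ be the centralizer of $A$ in $G$. Formula (1.1) gives the character of $J_G(V)$ on the regular elements of $G_A$ which contract $\n_G$. Any element of $G_A$ is moved into the contracting region by an open set of elements of $A$, so this determines the character of each $J_G(V)_\eta$. Proposition 1, applied to $G_A$, expresses it through representations induced from discrete series and their limits. Frobenius reciprocity and Blattner's formula \cite{HS1} then give the multiplicity of each $(K\cap G_A)$-type $\delta$. For an $L_M$-type $\tau$,
$$[J_G(V)_\eta:\tau]=\sum_\delta[J_G(V)_\eta:\delta]\,[\delta:\tau],$$
and this sum is finite by Lemma 1. Finally, if $P$ is the partition function of the weights of $UA$ in $\n_G/\n_H$, then
$$n_C(\mu,\nu)=\sum_{\eta\in\fa^\star}\ \sum_{\kappa\in\widehat U}P(\kappa,\nu+\rho_\n-\eta)\ b\big(J_G(V)_\eta,\mu-\kappa\big).$$

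\section{Analysis of the $L_M$-types and proof of Theorem 2}

We fix $C$ and put $\p_M=\m\cap\p$, so that $\p^\fa=\fa\oplus\p_M\oplus\s$. Let $S^\pm$ be the half spin modules of $\p_M$, labeled so that $S^+-S^-$ has character $e^{\rho_n}\prod_{\beta\in\Psi_n}(1-e^{-\beta})$. Let $\widetilde U\subset\widetilde L$ be the preimage of $U$. For an admissible $\widetilde L$-module $\mathcal F$ we write $\mathcal N(\mathcal F)=\sum_\lambda m(\mathcal F,\lambda)e^\lambda$, with $m$ as in (0.3). This is the sum of the Weyl numerators of its irreducible summands. By Weyl's formula,
$$b(Y,\mu)=m\big(Y\otimes(S^+-S^-),\mu+\rho_n\big).\eqno(4.1)$$

In \cite{Va} the noncompact roots of $H$ are removed from an explicit partition function. Here no partition function is given, and we remove them with the symbol of Parthasarathy's Dirac operator.

\begin{lem}
As a virtual $\widetilde L$-module, $Y_{C,\nu}\otimes(S^+-S^-)$ is an integer combination of finitely generated $\widetilde L$-equivariant $S(\s)$-modules supported in the null cone.
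\end{lem}

\pf It suffices to treat a term $H_j(\n_G,V)_\eta\otimes S(\fe)_\beta$. The first factor is a Harish-Chandra module for $G_A$. Replace it by its graded module for a good filtration. This does not change the $L_M$-types, and it gives a finitely generated graded $S(\p^\fa)$-module $\mathcal F$, admissible by Lemma 1.

Let $Z_i$ be an orthonormal basis of $\p_M$. The elements of $\fa$ and the element $\sum Z_i^2$ are $L_M$-invariant, so by (2.1) they act nilpotently on $\mathcal F$. Passing to the quotients of a finite filtration, we may assume that they act by zero. Let $\kappa_i$ be Clifford multiplication by $Z_i$, with $\kappa_i\kappa_j+\kappa_j\kappa_i=2\delta_{ij}$. The operator $D=\sum Z_i\otimes\kappa_i$ on $\mathcal F\otimes(S^+\oplus S^-)$ is odd, equivariant and $S(\p^\fa)$-linear. It satisfies
$$D^2=\sum Z_i^2=0,\qquad D\kappa_i+\kappa_iD=2Z_i.$$
Hence $\p_M$ annihilates the cohomology $\mathcal H^+\oplus\mathcal H^-$ of $D$. So $\mathcal H^\pm$ are finitely generated graded $S(\s)$-modules. They are admissible, and hence supported in the null cone. Since the isotypic components are finite dimensional, $\mathcal F\otimes(S^+-S^-)=\mathcal H^+-\mathcal H^-$. \fin

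The next lemma is modeled on Vogan's description of the $K$-theory of the nilpotent cone, see \cite{AV}.

\begin{lem}
Let $\mathcal F$ be a finitely generated $\widetilde L$-equivariant $S(\s)$-module supported in the null cone. Then $\mathcal N(\mathcal F)$ is a finite integer combination of series
$$\sum_{w\in W_c}\epsilon(w)\,e^{w(\lambda'+\rho_c)-\rho_c}\prod_{\beta\in\Phi_\gamma}\big(1+e^{w\beta}+e^{2w\beta}+\cdots\big),\eqno(4.2)$$
where $\lambda'$ is a character of $\widetilde U$ and $\gamma$ is as in (0.5).
\end{lem}

\pf Let $\mathbf L$ be the complexification of $\widetilde L$. By Hesselink \cite{He}, the null cone is a disjoint union of invariant locally closed strata $\Sigma_1,\dots,\Sigma_r$, with each $\Sigma_{\le i}=\Sigma_1\cup\dots\cup\Sigma_i$ closed, having the following property. For each $i$ there are a parabolic subgroup $\mathbf Q_i$ containing the negative Borel subgroup and a $\mathbf Q_i$-stable subspace $\s_i\subset\s$, whose weights are negative on a dominant vector $\gamma_i$, such that the proper map
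$$p_i:\mathbf L\times_{\mathbf Q_i}\s_i\longrightarrow\s$$
has image in $\Sigma_{\le i}$ and is an isomorphism over $\Sigma_i$. The result is stated there for connected groups. It holds for $\mathbf L$, which is generated by $\mathbf L^\circ$ and a central subgroup, because central elements preserve all these data. After a small perturbation, $\gamma_i$ is as in (0.5).

We use Grothendieck groups of equivariant coherent sheaves \cite[Ch.~5]{CG}. That of $\mathbf L\times_{\mathbf Q_i}\s_i$ is generated by the bundles $\mathcal E$ attached to finite dimensional $\mathbf Q_i$-modules $E$. It maps onto that of the open subset $\Sigma_i$. By the localization sequence and induction on $i$, the classes $Rp_{i*}\mathcal E$ generate the Grothendieck group of the null cone. On this group $\mathcal N$ is well defined and additive, by (2.1).

As a virtual $\widetilde L$-module, $Rp_{i*}\mathcal E$ is the sum over $k$ of the Euler characteristics of $E\otimes S^k(\s_i^\star)$ on $\mathbf L/\mathbf Q_i$. By the Borel--Weil--Bott theorem,
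$$\mathcal N(Rp_{i*}\mathcal E)=\sum_{w\in W_c}\epsilon(w)\,e^{w\rho_c-\rho_c}\,w\big(\operatorname{ch}E\cdot\operatorname{ch}S(\s_i^\star)\big).$$
Since $\s$ is self-dual, the weights of $\s_i^\star$ form a submultiset of $\Phi_{\gamma_i}$. For each remaining $\beta\in\Phi_{\gamma_i}$ we insert the factor $(1-e^\beta)(1+e^\beta+\cdots)=1$. The result is a finite combination of series (4.2). \fin

\noindent{\it Proof of Theorem 2:} By Lemmas 3 and 4, $\mathcal N(Y_{C,\nu}\otimes(S^+-S^-))$ is a finite integer combination of series (4.2). We take the coefficient of $e^{\mu+\rho_n}$. Only the series with $\lambda'=\lambda+\rho_n$, $\lambda\in\widehat U$, contribute, and such a series contributes $B(\gamma,\lambda;\mu)$. By (4.1), this proves the first assertion.

For a symmetric pair, $\m_0=\fl_M+\s$ is a Cartan decomposition, and $\gamma$ defines a $\theta$-stable Borel subalgebra of $\m_0$ whose noncompact weights are $\Phi_\gamma$. Consider the alternating sum of the modules cohomologically induced from a character of this Borel subalgebra, with bottom layer weight $\lambda+\rho_n$. It is a virtual Harish-Chandra module, the coherent continuation of a fundamental series. By Blattner's formula \cite[Ch.~V]{KV}, its multiplicity at the highest weight $\mu+\rho_n$ is $B(\gamma,\lambda;\mu)$. We take for $\pi_0$ the combination of these modules with coefficients $a_j$. \fin

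\noindent{\it Proof of Corollary 1:} By Theorem 1, the infinitesimal character of a composition factor has the form $(\mu+\rho,\nu)$, with $\nu$ in a finite set. These points lie in finitely many cosets of the lattice of algebraic characters. Each coset has finitely many sign patterns, and each infinitesimal character belongs to finitely many irreducible modules. So there are finitely many families.

Let $\sigma$ have infinitesimal character $\lambda$, and let $(\mu+\rho,\nu)=w\lambda$, where $w$ is an inner isomorphism of complex Cartan subalgebras. Translation by $\xi$ sends $X_C(\mu,\nu)$ to $X_C(\mu+w\xi|_U,\nu+w\xi|_\fa)$, because coherent continuation commutes with induction \cite{SV} and the signs on the imaginary roots do not change. This is a bijection between the parameters for $\lambda$ and those for $\lambda+\xi$. Thus Theorem 1 gives
$$m^H(V,\sigma_\xi)=\sum_C\sum_{(\mu+\rho,\nu)=w\lambda}\frac{[X_C(\mu,\nu):\sigma]}{|W(H,C)|}\ n_C(\mu+w\xi|_U,\ \nu+w\xi|_\fa),$$
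where the inner sum is over the pairs $(\mu,\nu)$ and does not depend on $\xi$. Each term vanishes unless its last argument lies in a finite set. For each value of that argument, Theorem 2 writes the term as a finite combination of shifted partition functions. These are piecewise quasi-polynomial \cite{St}.

If $V$ has real infinitesimal character, then by the Casselman--Osborne theorem the exponents of $H_\ast(\n_G,V)$ are real on $\fa_\R$. Hence so is each $\nu$ with $Y_{C,\nu}\ne0$, and $(\mu+\rho,\nu)$ is real. \fin

\section{Intertwining operators and unitary representations}

We return to the notation of section 2. The next proposition says that an intertwining operator from $V$ to an induced representation of $H$ depends only on a finite jet along $\n_G$.

\begin{pro}
Let $\tau$ be an irreducible Harish-Chandra module for $M$, let $\nu\in\fa^\star$, and let $k\ge1$ satisfy $kc>\re(\nu+\rho_\n)(x)-d$. Then
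$$\operatorname{Hom}_{\h,L}\big(V,\Ind_{MAN}^H(\tau\otimes e^\nu)\big)\simeq\operatorname{Hom}_{\m+\fa,L_M}\big(V/(\n_HV+\n_G^kV),\ \tau\otimes e^{\nu+\rho_\n}\big).$$
\end{pro}

\pf By Frobenius reciprocity, the left side is the space of maps from $H_0(\n_H,V)$ to $\tau\otimes e^{\nu+\rho_\n}$. The module $V/(\n_HV+\n_G^kV)$ is the cokernel of
$$H_0(\n_H,\n_G^{\otimes k}\otimes V)\longrightarrow H_0(\n_H,V).$$
Filter $\n_G^{\otimes k}$ by the eigenvalues of $x$. By Proposition 2, each exponent $\eta$ of the source has $\re\eta(x)\ge kc+d$. So $\nu+\rho_\n$ is not among them, and every map to $\tau\otimes e^{\nu+\rho_\n}$ factors through the cokernel. \fin

\begin{cor}
Assume $V$ is unitary. Let $\tau$ be tempered and $\re\nu$ strictly antidominant, and let $\sigma$ be the unique irreducible submodule of $\Ind_{MAN}^H(\tau\otimes e^\nu)$. Then $m^H(V,\sigma)$ is the dimension of the right hand side in Proposition 3.
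\end{cor}

Indeed, $V$ is then a direct sum of irreducible $(\h,L)$-modules, and only the copies of $\sigma$ map nontrivially to the induced module. When $\re(\nu+\rho_\n)(x)<d+c$ we may take $k=1$. If, besides, $MAN$ is minimal, then $m^H(V,\sigma)$ is the multiplicity of the compact type $\tau$ in $(V/\n_GV)_{\nu+\rho_\n}$, a Harish-Chandra module for $G_A$.

\section{A tensor product and a minimal representation}

\itm{6.1} Let $H=SL_2(\R)$ be the diagonal of $G=H\times H$. Let $D_k^\pm$ be the module with extreme $L$-type $\pm k$, $k\ge1$, and take $V=\CC^2\boxtimes D_1^+$. On the compact Cartan subgroup, with $\Psi=\{2\}$, the only nonzero coefficients are $b(V,0)=b(V,-2)=-1$. They contribute $-\Theta_0-\Theta_{-2}=D_2^+-D_2^-$. On the split Cartan subgroup, writing $t^\eta$ for the exponent $\eta$,
$$J_G(V)\otimes S(\fe)=\frac{(t^{-1}-t^3)\,t}{1-t^2}=1+t^2,\qquad\rho_\n=1.$$
The only antidominant $\nu$ is $-1$, and the opposite chamber gives $\nu=1$. Since $|W(H,C)|=2$, they contribute one principal series, equal to $\CC+D_2^++D_2^-$. The total is $\CC+2D_2^+$. This agrees with the filtration of $V$ by the Verma modules of lowest weights $0$ and $2$.

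\itm{6.2} Let $V$ be the minimal representation of $SO_0(4,4)$, and let $H=SO_0(4,1)\times SO(3)$. Let $\tau_l$ be the representation of $SO(3)$ of dimension $2l+1$. By \cite{KO}, $V=\bigoplus_{l\ge0}\sigma_l\boxtimes\tau_l$, where $\sigma_l$ is the Langlands quotient of $\Ind(\tau_l\otimes e^{1/2})$, in the normalization $\rho_\n=3/2$. For $l\ge1$ the other two factors of this principal series are discrete series, while $\sigma_0$ is a complementary series. So in Theorem 1 the noncompact Cartan subgroup contributes exactly at $\nu=\pm1/2$, with $Y_{C,\nu}=\bigoplus_l\tau_l\boxtimes\tau_l$. These are the compact types of the minimal representation of $SO_0(3,3)$. The compact Cartan subgroup subtracts the discrete series. Thus one value of $\nu$, up to sign, accounts for infinitely many nontempered constituents. The $L$-types of $\sigma_0$ are those of every spherical principal series, so they alone could not have identified it.

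\end{document}
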